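\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\D}{\Delta}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\cores}{cor}

\title{Scott's coherence theorem and splittings for pro-$p$ Poincar\'e duality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Scott and Shalen proved that every finitely generated subgroup of a $3$-manifold group is finitely presented. We prove the same for every pro-$p$ Poincar\'e duality group of dimension $3$, for the pro-$p$ completion of the fundamental group of every compact orientable $3$-manifold, and for certain Galois groups with restricted ramification. In dimension $n\geq 3$ we show that subgroups of type $FP_{n-2}$ are of type $FP_\infty$. We also obtain a decomposition theorem of Stallings type with infinite edge groups: a pro-$p$ $PD^3$-group with a proper, non-free, finitely generated malnormal subgroup splits over a Demushkin group.
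\end{abstract}

\section{Introduction}

Stallings' theorem on ends grew out of the sphere theorem for $3$-manifolds. A few years later the analysis of free decompositions led Scott \cite{Sc} and, independently, Shalen to a second basic result. A group is called \emph{coherent} if all its finitely generated subgroups are finitely presented.

\begin{theorem}[G.P.~Scott, P.B.~Shalen]\label{scott}
The fundamental group of a $3$-manifold is coherent.
\end{theorem}

The proof uses the loop theorem. Whether abstract Poincar\'e duality groups of dimension $3$ ($PD^3$-groups) are coherent is a long-standing problem; see \cite{Wall}.

For pro-$p$ groups, virtual forms of Stallings' theorem were proved by Herfort and Zalesskii \cite{HZ} and by Weigel and Zalesskii \cite{WZ}. Aguiar and Zalesskii \cite{AZ} extended them to infinite edge groups, with Poincar\'e duality groups and pro-$p$ completions of $3$-manifold groups among the motivating examples. For these groups there is now a substantial decomposition theory \cite{KZ,Wilkes,CaZ2,Z}. As far as we know, it has had no counterpart of Theorem \ref{scott}, and finite presentability of subgroups has had to be assumed. Theorem \ref{scott} does not help even for pro-$p$ completions, since a finitely generated closed subgroup need not meet the discrete group. Our main result supplies this counterpart. We write $d(H)$ and $r(H)$ for the minimal numbers of generators and relations of a pro-$p$ group $H$; subgroups are always closed.

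\begin{theorem}\label{main}
Every pro-$p$ $PD^3$-group $G$ is coherent. Moreover, if $H\neq 1$ is a finitely generated subgroup of infinite index in $G$, then $r(H)\leq d(H)-1$.
\end{theorem}

The inequality is the one satisfied by the Betti numbers of a compact aspherical $3$-manifold with boundary, and it is attained by $\Z_p^2\leq \Z_p^3$. No splitting or fibration of $G$ is assumed. As a first application, Castellano and Zalesskii \cite{CaZ1} showed that a non-trivial finitely presented subnormal subgroup of infinite index in a pro-$p$ $PD^3$-group is procyclic or Demushkin. By Theorem \ref{main}, finite generation suffices.

The phenomenon persists in higher dimensions.

\begin{theorem}\label{higher}
Let $G$ be a pro-$p$ $PD^n$-group with $n\geq 3$. Every subgroup of $G$ of type $FP_{n-2}$ is of type $FP_\infty$.
\end{theorem}

Thus finitely presented subgroups of pro-$p$ $PD^4$-groups are of type $FP_\infty$. Finite generation is not enough here. The direct square of a pro-$p$ surface group of genus $2$ contains the direct square of a free pro-$p$ group of rank $2$, which is not coherent.

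The pro-$p$ completion of a $3$-manifold group need not be a $PD^3$-group, even when the manifold is closed and aspherical. The next theorem needs no hypothesis on the completion.

\begin{theorem}\label{manifold}
For every prime $p$, the pro-$p$ completion of the fundamental group of a compact connected orientable $3$-manifold is coherent.
\end{theorem}

There is also an arithmetic version.

\begin{theorem}\label{galois}
Let $L$ be a totally imaginary number field containing a primitive $p$-th root of unity, and let $S$ be a finite set of finite primes of $L$ containing those above $p$. Then the Galois group of the maximal $p$-extension of $L$ unramified outside $S$ is coherent.
\end{theorem}

Under Iwasawa's conjecture $\mu=0$ this group is free-by-$\Z_p$, and coherence follows from the Hochschild--Serre spectral sequence. Our proof is unconditional.

The theorems of \cite{WZ,AZ} start from a splitting of an open subgroup. Our method produces a splitting from a single malnormal subgroup, and identifies the edge groups.

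\begin{theorem}\label{core}
Let $G$ be a pro-$p$ $PD^3$-group and $K\neq G$ a finitely generated malnormal subgroup which is neither free nor a non-trivial free pro-$p$ product. Then $G$ is the fundamental group of a finite graph of pro-$p$ groups in which one vertex has group $K$, every edge has exactly one endpoint at this vertex, and the edge groups $S_1,\dots,S_t$ are infinite Demushkin groups. Moreover,
\[
H^2(K,\Fp[[K]])\cong\ker\Big(\bigoplus_{i=1}^t\Fp[[K/S_i]]\to\Fp\Big).
\]
\end{theorem}

So $K$ sits in $G$ like the group of a compact submanifold with incompressible boundary.

\begin{corollary}\label{split}
If a pro-$p$ $PD^3$-group $G$ has a proper, non-free, finitely generated malnormal subgroup, then $G$ splits as a non-trivial amalgamated free pro-$p$ product or a pro-$p$ HNN-extension over an infinite Demushkin group.
\end{corollary}

All these results rest on one statement. For a profinite $G$-space $X$, let $\D(X)$ be the kernel of the augmentation $\Fp[[X]]\to\Fp$. Let $M$ be a profinite $\Fp[[G]]$-module. We call a class in $H_m(G,M)$ \emph{peripheral} if it is the image of a class in $H_m(G,\D(X))$ under a $G$-homomorphism $\D(X)\to M$, for some non-empty $X$. We call $G$ \emph{$m$-peripheral} if, for every $M$, all classes in $H_m(G,M)$ are peripheral. Put $b_i(H)=\dim H_i(H,\Fp)$.

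\begin{theorem}[Finiteness Theorem]\label{finiteness}
Let $m\geq 2$, let $G$ be a torsion-free $m$-peripheral pro-$p$ group, and let $H$ be a subgroup of type $FP_{m-1}$. Then $b_m(H)\leq b_{m-1}(H)+b_1(H)$; in particular $H$ is of type $FP_m$. If $m=2$, then $b_2(H)\leq b_1(H)$.
\end{theorem}

The central step is that being $m$-peripheral passes to malnormal subgroups. We then apply this to the smallest malnormal subgroup containing $H$ in a suitable open subgroup of $G$.

Several ideas come from abstract group theory. Kapovich and Kleiner \cite{KK} found peripheral surface subgroups in one-ended $FP_2$ subgroups of $PD^3$-groups by coarse Alexander duality, and Theorem \ref{core} is modelled on their work and on that of Kropholler \cite{Kr}. The passage from derivations to trees is that of \cite{DD}. These arguments use finite supports or coarse geometry, which are not available here; we use the augmentation filtration of the group algebra of an induced module instead. Malnormality of kernels of $\ell^2$-cocycles was exploited by Peterson and Thom \cite{PT}. Rank functions were applied to coherence by Jaikin-Zapirain and Linton \cite{JL}, and the rank that we use appears in \cite{BLLS,JS}.

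\medskip
Section 2 collects the background. Section 3 treats malnormal subgroups. Section 4 proves the Finiteness Theorem and Theorems \ref{main} and \ref{higher}, and Section 5 proves Theorem \ref{core} and its corollary. The applications to Galois groups and $3$-manifolds occupy Section 6.

\section{Modules, duality and pro-$p$ trees}

General references are \cite{RZ,SW,NSW,Ribes}. We put $k=\Fp$. Groups are pro-$p$ unless said otherwise, and maps are continuous. A \emph{$G$-module} is a profinite left $k[[G]]$-module. The symbol $\otimes$ denotes the completed tensor product, taken over $k$ with diagonal action if no ring is indicated. We write $\Ind_K^GM=k[[G]]\otimes_{k[[K]]}M$.

\subsection{Homology and projective modules}

We use the following standard facts without further mention.
\begin{itemize}
\item Inverse limits of modules are exact. Homology commutes with them, and with intersections of descending families of subgroups.
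\item $H_i(K,M)\cong H_i(G,\Ind_K^GM)$, and $A\otimes \Ind_K^GM\cong\Ind_K^G(A\otimes M)$ for a $G$-module $A$.
\item Every non-zero $G$-module maps onto $k$.
\item A $G$-module $P$ is projective if and only if $H_1(G,P)=0$, if and only if $P\cong\Ind_1^GV$ for some $V$. Hence projective modules are closed under inverse limits and under tensoring with arbitrary modules. If $P$ is projective, then $P^G=0$ for infinite $G$, and $H^1(G,P)=0$ for finite $G$.
\item $d(G)=b_1(G)$ and $r(G)=b_2(G)$. The group $G$ is of type $FP_m$ if and only if $b_i(G)<\infty$ for $i\leq m$.
\end{itemize}

\begin{lem}\label{free}
Let $Y$ be a closed invariant subset of a profinite $G$-space $X$. If $G$ acts freely on $X\setminus Y$, then $k[[X]]/k[[Y]]$ is projective.
\end{lem}

\begin{proof}
This module is the inverse limit of the modules $k[[X\setminus W]]$, where $W$ runs over the clopen invariant sets containing $Y$. A free action on a profinite space has a continuous section \cite[Lemma 5.6.5]{RZ}, so these modules are free.
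\end{proof}

A subgroup $K\leq G$ is \emph{malnormal} if $K\cap gKg^{-1}=1$ for all $g\notin K$. We allow $K=1$ and $K=G$. Malnormality is transitive and is preserved by arbitrary intersections.

\begin{lem}\label{mackey}
Let $K$ be malnormal in $G$ and let $M$ be a $K$-module. Then $\D(G/K)$ is a projective $K$-module, and $\Ind_K^GM=M\oplus P$ as a $K$-module, with $P$ projective.
\end{lem}

\begin{proof}
The group $K$ acts freely on $G/K$ away from the trivial coset, which gives the first claim. Also $K\times K$ acts freely on the complement of $K$ in $G$. By Lemma \ref{free}, $k[[G]]$ is the direct sum of $k[[K]]$ and a free $k[[K]]$-bimodule. Now tensor with $M$ over $k[[K]]$.
\end{proof}

\subsection{Duality}

Let $G$ be of type $FP_\infty$ with $\cd G\leq m$. Put
\[
D_G=H^m(G,k[[G]])=\varprojlim H^m(U,k),
\]
where the limit is over open subgroups and corestrictions, and regard $D_G$ as a left module. Dualizing the last map of a finite free resolution shows that $D_G$ is finitely presented and that, naturally in $M$,
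\begin{equation}\label{rep}
H_m(G,M)\cong\Hom_G(D_G,M).
\end{equation}
The class in $H_m(G,D_G)$ corresponding to the identity is the \emph{universal class}.

A $PD^n$-group $G$ is of type $FP_\infty$ and has cohomological dimension $n$, so it is torsion-free. Cap product with a generator $[G]$ of $H_n(G,k)$ gives isomorphisms $H^i(G,M)\cong H_{n-i}(G,M)$ for all $M$. If $H$ has infinite index in $G$, then $H_n(H,k)\cong k[[G/H]]^G=0$, so $\cd H\leq n-1$. The $PD^2$-groups are the infinite Demushkin groups. A finitely presented group $S$ with $\cd S=2$ and $\dim D_S=1$ is a $PD^2$-group \cite[Theorem 3.7.2]{NSW}.

\subsection{Derivations and affine actions}\label{affine}

Let $c\colon G\to M$ be a derivation. We write $M[c]$ for the space $M$ with the action
\[
g*v=gv+c(g).
\]
This action has a fixed point if and only if $c$ is inner.

We may view $k[[M[c]]]$ as the completed group algebra of the additive group $M$, with group elements $[v]$. Its augmentation ideal is $I=\D(M[c])$, and $I=\varprojlim I/I^j$, where the powers are closed. Put
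\[
\Sigma^j(M)=I^j/I^{j+1}.
\]
For finite $M$, the graded ring $\bigoplus_j\Sigma^j(M)$ is the symmetric algebra of $M$ modulo the $p$-th powers of the elements of $M$.

The affine action of $g$ on the group algebra is the linear action followed by multiplication by $[c(g)]\in 1+I$. So it preserves each $I^j$, and \emph{the action induced on $\Sigma^j(M)$ does not depend on $c$}. In particular, there is a $G$-homomorphism
\[
\lambda\colon\D(M[c])\to M,\qquad [v]-[v']\mapsto v-v'.
\]
It is natural in the pair $(M,c)$. It carries the derivation $\tilde c(g)=[c(g)]-[0]$ to $c$.

\begin{lem}\label{peripheral}
\begin{enumerate}
\item[(a)] A class in $H_m(G,M)$ is peripheral if and only if it lies in $\lambda_*H_m(G,\D(M[c]))$ for some derivation $c\colon G\to M$.
\item[(b)] Open subgroups of $m$-peripheral groups are $m$-peripheral.
\item[(c)] If there is a surjection $\theta\colon H^1(G,M)\to H_m(G,M)$ natural in $M$, then $G$ is $m$-peripheral. In particular $PD^n$-groups are $(n-1)$-peripheral.
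\end{enumerate}
\end{lem}

\begin{proof}
(a) Given $\phi\colon\D(X)\to M$, choose $x_0\in X$ and put $c(g)=\phi(gx_0-x_0)$. Then $x\mapsto\phi(x-x_0)$ is a $G$-map $X\to M[c]$. The induced map $\D(X)\to\D(M[c])$ followed by $\lambda$ is $\phi$. The converse is clear.

(b) Let $U$ be open in $G$. The inverse of the isomorphism $H_m(U,M)\to H_m(G,\Ind_U^GM)$ is the transfer followed by the projection $\Ind_U^GM\to M$. Both preserve peripheral classes.

(c) We have $\theta(c)=\lambda_*\theta(\tilde c)$.
\end{proof}

\subsection{The rank of a module}\label{rank}

Let $M$ be a finitely generated $G$-module. For open normal subgroups $N'\leq N$, Nakayama's lemma gives $\dim H_0(N',M)\leq [N:N']\dim H_0(N,M)$. So we may define
\[
\rk M=\lim_N\frac{\dim H_0(N,M)}{[G:N]}=\inf_N\frac{\dim H_0(N,M)}{[G:N]}.
\]
We have $\rk k[[G]]=1$. An exact sequence $A\to B\to C\to 0$ gives $\rk C\leq\rk B\leq\rk A+\rk C$. Induction preserves rank, because
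\[
\dim H_0(N,\Ind_H^GM)=[G:HN]\dim H_0(H\cap N,M).
\]
In particular $\rk k[[G/H]]=0$ if $H$ is infinite.

Call $M$ \emph{fixed-point-free} if no non-trivial element of $G$ fixes a non-zero element of $M$.

\begin{lem}\label{fpf}
Let $G$ be torsion-free.
\begin{enumerate}
\item[(a)] A finitely generated $G$-module $M$ with $\rk M>0$ has a non-zero fixed-point-free quotient.
\item[(b)] If $M$ is fixed-point-free and $c\colon G\to M$ is a derivation, then $c^{-1}(0)$ is a malnormal subgroup of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Consider the submodules $L$ with $\rk(M/L)=\rk M$. Let $L$ be the closure of the union of a chain $(L_i)$ of such submodules. For each $N$ the space $H_0(N,M)$ is finite, so $H_0(N,M/L)=H_0(N,M/L_i)$ for some $i$. This space has dimension at least $[G:N]\rk M$. Hence $\rk(M/L)=\rk M$, and Zorn's lemma gives a maximal $L$.

Suppose that $g\neq1$ fixes $v\in M/L$. The submodule generated by $v$ is a quotient of $k[[G/\overline{\langle g\rangle}]]$, so it has rank $0$. By maximality, $v=0$.

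(b) The set $c^{-1}(0)$ is the stabilizer of $0\in M[c]$. An element fixing two distinct points of $M[c]$ fixes their difference in $M$, so it is trivial.
\end{proof}

\subsection{Pro-$p$ trees}\label{trees}

All our profinite graphs have closed edge set. Such a graph $T$ is a pro-$p$ tree if and only if
\[
0\to k[[E(T)]]\to k[[V(T)]]\to k\to 0
\]
is exact, that is, $T$ is connected and its boundary map is injective. We need three facts about a group $G$ acting on a pro-$p$ tree $T$.
\begin{itemize}
\item There is a minimal $G$-invariant subtree \cite[Lemma 3.11]{RZ2}.
\item If $G\backslash T$ is finite, then $G$ is the fundamental group of the graph of stabilizers over $G\backslash T$ \cite[Section 6.6]{Ribes}.
\item If $G$ is finitely generated and fixes no vertex, then $G$ splits as a non-trivial amalgamated free pro-$p$ product or an HNN-extension over an edge stabilizer \cite[Theorem 4.2]{CZ}.
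\end{itemize}

\section{Peripheral classes and malnormal subgroups}

In this section $G$ is torsion-free, $K$ is malnormal in $G$, $M$ is a $K$-module and $\MM=\Ind_K^GM$. Nothing is assumed to be finitely generated.

\begin{lem}\label{graded}
For $j\geq 1$, the natural map $\Ind_K^G\Sigma^j(M)\to \Sigma^j(\MM)$ is injective, and its cokernel $Q$ is projective.
\end{lem}

\begin{proof}
Both functors commute with inverse limits, so we may assume that $M$ is finite. Let $N$ run over the open normal subgroups of $G$ such that $K\cap N$ acts trivially on $M$. Regard $M$ as a $KN$-module on which $N$ acts trivially. Put $X=G/K$ and $X_N=G/KN$. Then $\MM=\varprojlim\MM_N$, where
\[
\MM_N=\Ind_{KN}^GM=\bigoplus_{x\in X_N}M_x.
\]
Write $X^{(j)}=\varprojlim X_N^{(j)}$ for the space of unordered $j$-tuples of points of $X$, with repetitions allowed. For $\nu=\{x_1,\dots,x_j\}\in X_N^{(j)}$, let $\Sigma_\nu$ be the span of the products $v_1\cdots v_j$ with $v_i\in M_{x_i}$. Then
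\[
\Sigma^j(\MM_N)=\bigoplus_{\nu\in X_N^{(j)}}\Sigma_\nu ,
\]
and this decomposition is compatible with the action of $G$ and with the transition maps. The constant tuples contribute $\Ind_{KN}^G\Sigma^j(M)$. Passing to the limit proves injectivity. It also gives $Q=\varprojlim Q_N$, where $Q_N$ is the quotient of $\Sigma^j(\MM_N)$ formed by the summands with $\nu$ non-constant.

Fix $N$, and let $Z\subseteq X^{(j)}$ be the clopen set of tuples whose image in $X_N^{(j)}$ is non-constant. The stabilizer of a point of $Z$ has a subgroup of finite index that fixes two distinct points of $X$. This subgroup is trivial because $K$ is malnormal. As $G$ is torsion-free, it follows that $G$ acts freely on $Z$. So there is a continuous $G$-map $Z\to G$.

For $N'\leq N$, let $Z_{N'}$ be the image of $Z$ in $X_{N'}^{(j)}$. The map $Q\to Q_N$ factors through
\[
Q'=\varprojlim_{N'\leq N}\ \bigoplus_{\nu\in Z_{N'}}\Sigma_\nu .
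\]
Let $V$ be any open subgroup of $G$. The composite $Z\to G\to G/V$ factors through $Z_{N'}$ for all sufficiently small $N'$. Grouping the summands by their image in $G/V$, we see that $Q'$ is induced from a $V$-submodule. Hence $H_1(V,Q')\to H_1(G,Q')$ is onto. Surjections of compact groups are preserved by inverse limits, and $\varprojlim_VH_1(V,Q')=H_1(1,Q')=0$. Thus $H_1(G,Q')=0$.

Therefore $H_1(G,Q)\to H_1(G,Q_N)$ is zero for every $N$, and so $H_1(G,Q)=0$.
\end{proof}

\begin{cor}\label{forest}
Let $f\colon G\to\MM$ be a derivation with $f(K)\subseteq M$, and put $c=f|_K$. Then the natural map $\Ind_K^G\D(M[c])\to\D(\MM[f])$ is injective with projective cokernel.
\end{cor}

\begin{proof}
This map respects the filtrations of Subsection \ref{affine}, and on the graded pieces it is the map of Lemma \ref{graded}. By the snake lemma and induction, the assertion holds modulo the $j$-th terms of the filtrations. Pass to the limit over $j$.
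\end{proof}

\begin{prop}\label{heredity}
If $m\geq2$ and $G$ is $m$-peripheral, then so is $K$.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the class of $G$-modules $A$ for which $\D(G/K)\otimes A$ is projective. It is closed under extensions and inverse limits, and it contains the projective modules. By Lemma \ref{mackey} it contains all modules induced from $K$. So it contains $\Sigma^j(\MM)$ for $j\geq 1$, by Lemma \ref{graded}. Consequently it contains $\D(\MM[f])$ for \emph{every} derivation $f\colon G\to\MM$.

For $A\in\mathcal C$, the exact sequence
\[
0\to\D(G/K)\otimes A\to\Ind_K^GA\to A\to0
\]
shows that $\cores\colon H_m(K,A)\to H_m(G,A)$ is bijective. Here we use that $m\geq2$.

Let $z\in H_m(K,M)$, and let $\iota\colon M\to\MM$ be the inclusion. By Lemma \ref{peripheral}(a), the class $\cores(\iota_*z)$ lies in $\lambda_*H_m(G,\D(\MM[f]))$ for some $f$. Both $\MM$ and $\D(\MM[f])$ belong to $\mathcal C$. Hence $\iota_*z=\lambda_*y$ for some $y\in H_m(K,\D(\MM[f]))$. Lemma \ref{mackey} gives a $K$-retraction $\pi\colon\MM\to M$, and $z=(\pi\lambda)_*y$ is peripheral.
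\end{proof}

\section{The proof of the Finiteness Theorem}

Let $I_H$ denote the augmentation ideal of $k[[H]]$. Derivations $H\to M$ correspond to homomorphisms $I_H\to M$.

\begin{prop}\label{inequality}
Let $G$ be torsion-free and $m$-peripheral, with $m\geq2$. Let $H\leq G$ be finitely generated and let $M$ be a finitely generated $H$-module. Suppose there is $z\in H_m(H,M)$ such that $\phi_*z\neq0$ for every non-zero $H$-homomorphism $\phi\colon M\to k$. Then $\rk M\leq\rk I_H$.
\end{prop}

\begin{proof}
There are only finitely many $\phi$, and $H_m(H,k)=\varprojlim H_m(U,k)$ over the open subgroups $U\geq H$. Choose $U$ so that, for all $\phi\neq 0$, the class $\phi_*z$ has non-zero image in $H_m(U,k)$.

Let $K$ be the intersection of all malnormal subgroups of $U$ containing $H$; possibly $K=U$. Then $K$ is malnormal in $U$, so it is $m$-peripheral by Lemma \ref{peripheral}(b) and Proposition \ref{heredity}. By transitivity, no proper malnormal subgroup of $K$ contains $H$.

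Put $A=\Ind_H^KM$, and let $z_K\in H_m(K,A)$ correspond to $z$. By Lemma \ref{peripheral}(a), there is a derivation $c\colon K\to A$ with
\[
z_K\in\lambda_*H_m(K,\D(A[c])).
\]
The submodule $B$ of $A$ generated by $c(H)$ is a quotient of $\Ind_H^KI_H$. Hence
\[
\rk(A/B)\geq\rk M-\rk I_H.
\]

Suppose that the right side is positive. By Lemma \ref{fpf}(a), there is a surjection $q\colon A\to\bar A$ onto a non-zero fixed-point-free $K$-module, with $q(B)=0$. The derivation $qc$ vanishes on $H$. By Lemma \ref{fpf}(b) its zero set is a malnormal subgroup of $K$, so $qc=0$.

By naturality of $\lambda$, the class $q_*z_K$ therefore comes from $H_m(K,\D(\bar A[0]))$. The group $K$ fixes the origin of $\bar A[0]$ and acts freely on its complement. So $\D(\bar A[0])$ is projective by Lemma \ref{free}, and $q_*z_K=0$.

Now compose $q$ with a surjection $\bar A\to k$. Since $M$ generates $A$, the composite restricts to a non-zero map $\phi\colon M\to k$. The image of $\phi_*z$ in $H_m(K,k)$ is zero, and hence so is its image in $H_m(U,k)$. This contradicts the choice of $U$.
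\end{proof}

\begin{proof}[Proof of Theorem \ref{finiteness}]
Put $\Lambda=k[[H]]$ and let $P_*\to k$ be a minimal free resolution by right $\Lambda$-modules. Thus $P_i\otimes_\Lambda k=H_i(H,k)$, and $P_{m-1}$ has a basis $f_1,\dots,f_b$ with $b=b_{m-1}(H)$.

Let $w$ be any integer with $0\leq w\leq b_m(H)$. Choose $e_1,\dots,e_w\in P_m$ whose images $\bar e_i\in H_m(H,k)$ are linearly independent, and write $\partial e_i=\sum_jf_ja_{ji}$. Let $M$ be the left $\Lambda$-module with generators $u_1,\dots,u_w$ and relations
\[
\sum_{i=1}^wa_{ji}u_i=0\qquad(1\leq j\leq b).
\]
Then $\sum_ie_i\otimes u_i$ is a cycle in $P_m\otimes_\Lambda M$. Its class $z$ satisfies $\phi_*z=\sum_i\phi(u_i)\bar e_i\neq0$ for every non-zero $\phi\colon M\to k$. Proposition \ref{inequality} gives
\[
w-b\leq\rk M\leq\rk I_H\leq b_1(H).
\]
This proves the first assertion.

Now let $m=2$, so that $b=b_1(H)$. For $N$ open and normal in $H$, put $R=k[H/N]$. The matrix $(a_{ji})$ defines a map $R^b\to R^w$ on rows and a map $R^w\to R^b$ on columns. These maps are adjoint for the non-degenerate pairing on $R$ that takes the coefficient of $1$ in a product. So they have the same rank $\rho_N$ over $k$.

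The cokernel of the first map is $H_0(N,M)$. The cokernel of the second maps onto the $N$-coinvariants of the right module $P_1/\partial P_2\cong I_H$, and inversion in $H$ identifies these with $H_0(N,I_H)$. Therefore
\[
\dim H_0(N,M)=w[H:N]-\rho_N,\qquad \dim H_0(N,I_H)\leq b[H:N]-\rho_N .
\]
It follows that $w-b\leq\rk M-\rk I_H\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
Open subgroups of $G$ are of type $FP_\infty$. If $H$ has infinite index, then $b_i(H)=0$ for $i\geq n$. Also $b_{n-1}(H)$ is finite, by Lemma \ref{peripheral}(c) and Theorem \ref{finiteness}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Coherence is the case $n=3$ of Theorem \ref{higher}. Let $H\neq1$ be finitely generated and of infinite index. Then $H$ is infinite and of type $FP_\infty$, with $\cd H\leq2$. For every open subgroup $N$ of $H$, Theorem \ref{finiteness} and multiplicativity of the Euler characteristic give
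\[
[H:N]\,\big(1-d(H)+r(H)\big)=1-d(N)+r(N)\leq1 .
\]
The index can be arbitrarily large, so $r(H)\leq d(H)-1$.
\end{proof}

\section{Splittings over Demushkin subgroups}

We need the torsion-free case of the pro-$p$ theorem on ends, a form of which is stated in Wingberg's preprint \cite{Win}. It follows quickly from Section 3, so we include a proof.

\begin{lem}\label{ends}
Let $K$ be a finitely generated torsion-free group which is neither free nor a non-trivial free pro-$p$ product. Then $H^1(K,P)=0$ for every projective $K$-module $P$.
\end{lem}

\begin{proof}
Let $c\colon K\to P$ be a derivation and put $X=P[c]$. Corollary \ref{forest}, applied to the malnormal subgroup $1$ of $K$, shows that $\D(X)$ is projective. So the map $H_i(K,k[[X]])\to H_i(K,k)$ is injective for $i=1$ and bijective for $i=2$.

Let $K_1,\dots,K_t$ be the stabilizers of points in distinct non-free orbits. The map $\bigoplus_jH_1(K_j,k)\to H_1(K,k[[X]])$ is injective. Indeed, it is the limit of the corresponding split injections for the finite quotients of $X$ that separate these orbits. Hence $t\leq d(K)$, and we may assume that all non-free orbits are listed.

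By Lemma \ref{free}, $k[[X]]$ is the direct sum of the modules $k[[K/K_j]]$ and a projective module. So $\bigoplus_jH_2(K_j,k)\to H_2(K,k)$ is onto. For a suitable free pro-$p$ group $F$ we obtain a map $K_1\amalg\dots\amalg K_t\amalg F\to K$ which is bijective on $H_1(-,k)$ and onto on $H_2(-,k)$. By the five-term exact sequence it is an isomorphism. The hypothesis forces $K_1=K$, so $c$ is inner.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
A proper malnormal subgroup of an infinite group has infinite index, so $\cd K=2$. By Theorem \ref{main}, $K$ is of type $FP_\infty$. Put $D=D_K$ and $\MM=\Ind_K^GD$. Let $z\in H_2(K,D)=H_2(G,\MM)$ be the universal class; it is non-zero.

Choose a derivation $f\colon G\to\MM$ with $f\cap[G]=z$. By Lemmas \ref{mackey} and \ref{ends}, after changing $f$ by an inner derivation we have $f(K)\subseteq D$. Put $c=f|_K$, and write $o$ for the trivial coset in $G/K$.

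\medskip
\emph{Step 1: construction of a tree.}
Define a profinite $G$-graph $\TT$ by
\[
V(\TT)=G/K\sqcup\MM[f],\qquad E(\TT)=G\times_KD[c],
\]
where the edge $(g,v)$ joins $go$ to $g*v$. The map $k[[E(\TT)]]\to k[[G/K]]$ is onto, with kernel $\Ind_K^G\D(D[c])$. So the boundary map of $\TT$ has the same kernel and cokernel as
\[
\Ind_K^G\D(D[c])\to k[[\MM[f]]].
\]
By Corollary \ref{forest}, the kernel is zero and the cokernel is an extension of $k$ by a projective submodule $P$. This extension splits, since $H^1(G,P)\cong H_2(G,P)=0$.

Write $\TT=\varprojlim\TT_i$ with $\TT_i$ finite $G$-graphs. The cokernel is $\varprojlim k[\pi_0(\TT_i)]$, and it contains a $G$-invariant element of augmentation $1$. Non-trivial finite orbits have size divisible by $p$, so $G$ fixes a point in each $\pi_0(\TT_i)$. By compactness these points can be chosen compatibly. The limit of the corresponding components is a connected $G$-invariant subgraph of $\TT$ with injective boundary map, that is, a pro-$p$ tree.

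Let $T$ be a minimal $G$-invariant subtree of it. Since $K\neq G$ and $f$ is not inner, $G$ fixes no vertex. So $E(T)=G\times_K\Omega$ for a non-empty closed $K$-invariant set $\Omega\subseteq D[c]$, and $V(T)=G/K\sqcup Y$ with $Y\subseteq\MM[f]$. Since $T$ is a tree, the natural map
\[
\Ind_K^G\D(\Omega)\to\D(Y)
\]
is an isomorphism. In particular $Y=G*\Omega$.

\medskip
\emph{Step 2: $D\cong\D(\Omega)$.}
Let $\eta\in H^1(G,\D(Y))$ be the class of the extension $0\to\D(Y)\to k[[Y]]\to k\to0$. By \eqref{rep}, the class $\eta\cap[G]\in H_2(K,\D(\Omega))$ is a homomorphism $\sigma\colon D\to\D(\Omega)$. The map $\lambda\colon\D(Y)\to\MM$ is induced from $\lambda\colon\D(\Omega)\to D$, and it sends $\eta$ to the class of $f$. Hence $\lambda\sigma=\mathrm{id}$, and $\sigma$ is injective.

Suppose that $\sigma$ is not onto. Then there is a non-zero $K$-map $\phi\colon\D(\Omega)\to k$ with $\phi\sigma=0$. By Poincar\'e duality, the induced map $\D(Y)\to k[[G/K]]$ kills $\eta$. So it extends to a $G$-map $\Phi\colon k[[Y]]\to k[[G/K]]$.

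For $\omega\in\Omega$, the image of $\Phi(\omega)$ in $k[[G/K]]/ko$ does not depend on $\omega$, so it is fixed by $K$. This $K$-module is projective and $K$ is infinite, so the image is zero. Thus $\Phi(\omega)=\psi(\omega)o$, where $\psi\colon\Omega\to k$ is continuous, $K$-invariant and non-constant. Put $\Omega_0=\psi^{-1}(0)$ and $\Omega_1=\Omega\setminus\Omega_0$.

Suppose that $g*\omega=g'*\omega'$ with $\omega\in\Omega_1$ and $\omega'\in\Omega$. Applying $\Phi$ gives $go=g'o$, and so the edges $(g,\omega)$ and $(g',\omega')$ coincide. It follows that $Y$ is the disjoint union of the closed sets $G*\Omega_0$ and $G*\Omega_1$, and that the endpoint map $G\times_K\Omega_1\to G*\Omega_1$ is a homeomorphism. Collapse each of these edges onto its endpoint in $G/K$. This retracts $T$ continuously onto a proper $G$-invariant subgraph, which is therefore a subtree. This contradicts minimality.

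So $\sigma$ is an isomorphism. As $D$ is finitely generated, $H_0(K,k[[\Omega]])$ is finite. Hence $\Omega=\bigsqcup_{i=1}^tK/S_i$ for finitely many subgroups $S_i$, and $G\backslash T$ is finite. Subsection \ref{trees} now gives the required graph of groups.

\medskip
\emph{Step 3: the groups $S_i$ are Demushkin.}
This is the usual argument for the boundary of a duality pair (cf.\ \cite{BE,Wilkes}). Identify $D$ with $\D(\Omega)$ by $\sigma$. Put $A=k[[\Omega]]$, with augmentation $\epsilon$, and let $\tau\in H^1(K,D)$ be the class of $0\to D\to A\to k\to0$.

Since $D$ is finitely presented, $H_1(K,A)$ is finite, so each $S_i$ is finitely generated. Since $D\neq 0$, the projection $D\to k[[K/S_i]]$ is non-zero. So $H_2(S_i,k)\neq0$ by \eqref{rep}, and $\cd S_i=2$.

By Lemma \ref{ends}, $H^i(K,k[[K]])=0$ for $i\neq2$. Thus $K$ is a duality group over $k$: cap product with $z$ gives isomorphisms
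\begin{equation}\label{dual}
H^i(K,M)\cong H_{2-i}(K,D\otimes M).
\end{equation}
The maps $\epsilon\otimes1$ and $1\otimes\epsilon$ give an exact sequence
\[
0\to D\otimes D\to\ker(A\otimes A\to k)\to D\oplus D\to0 .
\]
Over the two summands it restricts to the extensions $A\otimes D$ and $D\otimes A$. Let $\partial_1,\partial_2\colon H_2(K,D)\to H_1(K,D\otimes D)$ be their connecting maps. The map $\omega\mapsto\omega\otimes\omega$ splits the sequence over the diagonal of $D\oplus D$. Hence $\partial_1z=-\partial_2z=\pm\,\tau\cap z$.

For a finite $K$-module $M$, consider the exact sequence
\[
0\to H_2(K,D\otimes M)\to H_2(K,A\otimes M)\to H_2(K,M)\xrightarrow{\ \partial\ }H_1(K,D\otimes M).
\]
For $\phi\in\Hom_K(D,M)$ we have $\partial(\phi_*z)=(1\otimes\phi)_*\partial_1z=\pm(\phi_*\tau)\cap z$. By \eqref{dual}, this vanishes exactly when $\phi_*\tau=0$, that is, when $\phi$ extends to $A$. Also $H_2(K,D\otimes M)\cong\Hom_K(k,M)$. Therefore
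\[
\dim H_2(K,A\otimes M)=\dim\Hom_K(A,M).
\]

Take $M=k[K/N]$ with $N$ open and normal in $K$. The equality becomes
\[
\sum_{\omega\in N\backslash\Omega}b_2(N_\omega)=|N\backslash\Omega|.
\]
Each stabilizer $N_\omega$ has cohomological dimension $2$, so each summand is at least $1$. Hence $b_2(S_i\cap N)=1$ for all $i$ and $N$. Corestriction is onto in the top degree, so $\dim D_{S_i}=1$, and $S_i$ is a $PD^2$-group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{split}]
Write the given subgroup as a free pro-$p$ product of finitely many freely indecomposable factors. Some factor $K$ is not free. Free factors are malnormal \cite[Theorem 9.1.12]{RZ}, so $K$ is malnormal in $G$. The preceding proof gives an action of $G$ on a pro-$p$ tree with no fixed vertex and with infinite Demushkin edge stabilizers. Apply the last fact of Subsection \ref{trees}.
\end{proof}

\section{Galois groups and $3$-manifold groups}

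\subsection{Restricted ramification}

\begin{proof}[Proof of Theorem \ref{galois}]
Let $G$ be the Galois group in question. We recall some facts from \cite[Sections 8.3 and 10.4]{NSW}. The group $G$ is finitely presented and $\cd G\leq2$. Identify $\mu_p$ with $k$. If $U$ is an open subgroup with fixed field $E$, there is an exact sequence
\[
0\to Cl_S(E)/p\to H^2(U,k)\to k[S(E)]\to k\to0 .
\]
Here $S(E)$ is the set of primes of $E$ above $S$, and $Cl_S(E)$ is the $S$-class group. Corestriction corresponds to the norm on class groups and to the natural map on sets of primes.

By class field theory, $Cl_S(E)/p$ is a quotient of $H_1(U,k)$, compatibly with these maps. So its inverse limit is zero. Thus $D_G\cong\D(\Omega)$, where $\Omega=\varprojlim S(E)$. By \eqref{rep}, $G$ is $2$-peripheral, and Theorem \ref{finiteness} applies.
\end{proof}

\subsection{Pro-$p$ completions of $3$-manifold groups}

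Let $Y$ be a closed connected orientable $3$-manifold and let $G$ be the pro-$p$ completion of $\pi_1(Y)$. In this subsection we also allow profinite $\Z_p[[G]]$-modules.

We have $H_1(Y,\Z_p[[G]])=\varprojlim_U U^{ab}=0$. So the part in degrees at most $2$ of the cellular complex $C_*(Y,\Z_p[[G]])$ extends to a free resolution of $\Z_p$. Together with Poincar\'e duality, this gives a natural surjection
\[
\theta\colon H^1(G,M)=H^1(Y,M)\cong H_2(Y,M)\to H_2(G,M).
\]
By Lemma \ref{peripheral}(c), $G$ is $2$-peripheral. If $M$ is a quotient of $\Z_p[[G]]$, the same resolution shows that $\ker\theta$ is the image of $H^1(G,\Z_p[[G]])$.

It remains to control torsion. For a finite subgroup $F\leq G$ and $z\in H_2(F,k)=H_2(G,k[[G/F]])$, choose a derivation $f_z\colon G\to k[[G/F]]$ with $\theta(f_z)=z$. Its class is unique up to the image of $H^1(G,k[[G]])$. So the class of its restriction to any finite subgroup depends only on $z$.

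Call $z$ \emph{integral} if it comes from $H_2(F,\Z_p)$. If $F\neq1$, non-integral classes exist, because $H_1(F,\Z_p)$ has $p$-torsion.

\begin{lem}\label{integral}
If $f_z|_F$ is inner, then $z$ is integral.
\end{lem}

\begin{proof}
Put $X=G/F$, with trivial coset $o$. By naturality of $\theta$, it suffices to lift $f_z$ to a derivation into $\Z_p[[X]]$. By compactness, it suffices to lift its image in $k[X']$ to $\Z_p[X']$, for each finite quotient $G$-set $X'$ of $X$. We regard the points of $X'$ as clopen subsets of $X$.

We may assume that $f_z(F)=0$. Then $\delta(go,ho)=f_z(h)-f_z(g)$ defines an equivariant map $X\times X\to k[[X]]$ with $\delta(x,w)=\delta(x,y)+\delta(y,w)$. View elements of $k[[X]]$ as $k$-valued measures on $X$. For $a\in X'$, define a continuous function $E_a\colon X\times X\to1+t\,k[[t]]$, coefficient by coefficient, through the iterated integral equation
\[
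E_a(x,y)=1+t\int_aE_a(x,u)\,\delta(x,y)(du).
\]
For fixed $x$ and $y$, the function $R(w)=E_a(x,w)-E_a(x,y)E_a(y,w)$ satisfies
\[
R(w)=t\int_aR(u)\,\delta(y,w)(du).
\]
Hence $R=0$. Also $E_{ga}(gx,gy)=E_a(x,y)$.

The abelian pro-$p$ group $1+t\,k[[t]]$ is torsion-free, hence free abelian pro-$p$. So the homomorphism to $k$ given by the coefficient of $t$ lifts to a homomorphism $\ell$ to $\Z_p$. Then $g\mapsto\sum_{a\in X'}\ell(E_a(o,go))\,a$ is the required derivation.
\end{proof}

The first step of the next proof parallels Crisp's theorem on centralizers of torsion elements in $PD^3$-complexes \cite{Cr}.

\begin{lem}\label{torsion}
The group $G$ is virtually torsion-free.
\end{lem}

\begin{proof}
Let $C\leq G$ have order $p$, and let $z$ generate $H_2(C,k)$. This class is not integral. The fixed set of $C$ in $G/C$ is $W=N_G(C)/C$, and $C$ acts freely elsewhere. By Lemma \ref{free},
\[
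H^1(C,k[[G/C]])\cong k[[W]].
\]
The class of $f_z|_C$ is non-zero by Lemma \ref{integral}. It is invariant under right translation by $W$, since the pro-$p$ group $W$ acts trivially on the one-dimensional space $H_2(C,k)$. Hence $W$ is finite, and the class is a multiple of $\sum_{w\in W}w$.

Suppose that $C\leq E\leq G$ with $E\cong C_p\times C_p$. The image $z'\in H_2(E,k)$ of $z$ is not integral, because $C$ is a retract of $E$. We may take $f_{z'}$ to be the image of $f_z$ in $k[[G/E]]$.

The fibres of $W\to G/E$ have $p$ elements, so $f_{z'}$ is inner on $C$. It is therefore inner on all $G$-conjugates of $C$. Any other subgroup of order $p$ acts freely on $G/C$, so $f_z$, and hence $f_{z'}$, is inner on it too.

For any profinite $E$-space $X$, a class in $H^1(E,k[[X]])$ that vanishes on all subgroups of order $p$ is zero. Indeed, by taking limits one reduces to $X=E/E'$, and then $H^1(E,k[X])=\Hom(E',k)$. So $f_{z'}|_E$ is inner, which contradicts Lemma \ref{integral}.

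Thus $F=N_G(C)$ is finite, and its central subgroup $C$ is its only subgroup of order $p$. In particular $F$ is malnormal in $G$.

Let $C_1,\dots,C_s$ be pairwise non-conjugate subgroups of order $p$, with normalizers $F_i$. Choose non-integral classes $z_i\in H_2(F_i,k)$, and let $\chi_i\colon G\to k$ be $f_{z_i}$ followed by the augmentation. For $j\neq i$, the group $F_j$ acts freely on $G/F_i$, so $\chi_i|_{F_j}=0$. By Lemma \ref{mackey}, the augmentation induces an isomorphism $H^1(F_i,k[[G/F_i]])\cong H^1(F_i,k)$. So $\chi_i|_{F_i}\neq0$ by Lemma \ref{integral}.

The $\chi_i$ are therefore linearly independent, and $s\leq d(G)$. So $G$ has finitely many conjugacy classes of subgroups of order $p$, and some open normal subgroup contains none of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{manifold}]
A compact manifold with boundary is a retract of its double. So the pro-$p$ completion of its fundamental group embeds in that of the double, and we may assume that the manifold is closed.

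By Lemmas \ref{torsion} and \ref{peripheral}(b), $G$ has a torsion-free $2$-peripheral open subgroup $U$. If $H\leq G$ is finitely generated, then $H\cap U$ is finitely presented by Theorem \ref{finiteness}. Hence $H$ is finitely presented.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} M.P.S. Aguiar, P.A. Zalesskii, \emph{Generalized Stallings' decomposition theorem for pro-$p$ groups}, arXiv preprint, October 2021.

\bibitem{BLLS} N. Bergeron, P. Linnell, W. L\"uck, R. Sauer, \emph{On the growth of Betti numbers in $p$-adic analytic towers}, Groups Geom. Dyn. 8 (2014).

\bibitem{BE} R. Bieri, B. Eckmann, \emph{Relative homology and Poincar\'e duality for group pairs}, J. Pure Appl. Algebra 13 (1978).

\bibitem{CaZ1} I. Castellano, P. Zalesskii, \emph{Subgroups of pro-$p$ $PD^3$-groups}, Monatsh. Math. 195 (2021).

\bibitem{CaZ2} I. Castellano, P. Zalesskii, \emph{A pro-$p$ version of Sela's accessibility and Poincar\'e duality pro-$p$ groups}, arXiv:2206.01569.

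\bibitem{CZ} Z. Chatzidakis, P. Zalesskii, \emph{Pro-$p$ groups acting on trees with finitely many maximal vertex stabilizers up to conjugation}, Israel J. Math. 247 (2022).

\bibitem{Cr} J. Crisp, \emph{The decomposition of $3$-dimensional Poincar\'e complexes}, Comment. Math. Helv. 75 (2000).

\bibitem{DD} W. Dicks, M.J. Dunwoody, \emph{Groups Acting on Graphs}, Cambridge University Press, 1989.

\bibitem{HZ} W. Herfort, P.A. Zalesskii, \emph{Virtually free pro-$p$ groups}, Publ. Math. IH\'ES 118 (2013).

\bibitem{JL} A. Jaikin-Zapirain, M. Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. 201 (2025).

\bibitem{JS} A. Jaikin-Zapirain, M. Shusterman, \emph{The Hanna Neumann conjecture for Demushkin groups}, Adv. Math. 349 (2019).

\bibitem{KK} M. Kapovich, B. Kleiner, \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. 69 (2005).

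\bibitem{KZ} D.H. Kochloukova, P.A. Zalesskii, \emph{Profinite and pro-$p$ completions of Poincar\'e duality groups of dimension $3$}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem{Kr} P.H. Kropholler, \emph{An analogue of the torus decomposition theorem for certain Poincar\'e duality groups}, Proc. London Math. Soc. 60 (1990).

\bibitem{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.

\bibitem{PT} J. Peterson, A. Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. 185 (2011).

\bibitem{Ribes} L. Ribes, \emph{Profinite Graphs and Groups}, Springer, 2017.

\bibitem{RZ} L. Ribes, P. Zalesskii, \emph{Profinite Groups}, 2nd ed., Springer, 2010.

\bibitem{RZ2} L. Ribes, P. Zalesskii, \emph{Pro-$p$ trees and applications}, in: New Horizons in pro-$p$ Groups, Birkh\"auser, 2000.

\bibitem{Sc} G.P. Scott, \emph{Finitely generated $3$-manifold groups are finitely presented}, J. London Math. Soc. (2) 6 (1973).

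\bibitem{SW} P. Symonds, T. Weigel, \emph{Cohomology of $p$-adic analytic groups}, in: New Horizons in pro-$p$ Groups, Birkh\"auser, 2000.

\bibitem{Wall} C.T.C. Wall, \emph{Poincar\'e duality in dimension $3$}, Geom. Topol. Monogr. 7 (2004).

\bibitem{WZ} T. Weigel, P.A. Zalesskii, \emph{Virtually free pro-$p$ products}, arXiv:1305.4887.

\bibitem{Wilkes} G. Wilkes, \emph{Relative cohomology theory for profinite groups}, J. Pure Appl. Algebra 223 (2019).

\bibitem{Win} K. Wingberg, \emph{On the theory of ends of a pro-$p$ group}, arXiv:1305.0634.

\bibitem{Z} P. Zalesskii, \emph{JSJ decompositions of pro-$p$ groups}, arXiv:2511.22626.

\end{thebibliography}

\end{document}
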